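# Gaps between orbit distances for non-uniform hyperbolic lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a non-uniform lattice acting on hyperbolic $n$-space, and let $z,w$ be two points. We solve the analogue of the Davenport–Lewis problem for the numbers $\cosh d(z,\gamma w)$, $\gamma\in\Gamma$, when $n\ge 6$. The gaps between these numbers tend to zero unless $\Gamma$ is arithmetic and $z,w$ are rational, in which case the numbers lie in finitely many arithmetic progressions. For non-arithmetic $\Gamma$ the gaps near $X$ are $O(X^{-\delta})$, locally uniformly in both points. The Lax–Phillips theorem gives only $O(X^{2/(n+1)+\epsilon})$. For $n=4,5$ we prove the same statements for almost all $X$.

## 1. Introduction

### 1.1. Statement of the main results

We realize $\mathbb H^n$ as a sheet of the hyperboloid $\langle v,v\rangle=1$ in a real quadratic space $V$ of signature $(1,n)$, so that $\cosh d(z,w)=\langle z,w\rangle$. Throughout, $\Gamma$ is a discrete group of isometries of $\mathbb H^n$ whose quotient has finite volume and is not compact. Put
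$$\mathcal D(z,w)=\{\cosh d(z,\gamma w):\gamma\in\Gamma\},\qquad \Delta(X;z,w)=\min_{t\in\mathcal D(z,w)}|t-X|.$$

Call the pair $(z,w)$ *rational* if a subgroup of finite index in $\Gamma$ preserves a lattice $L\subset V$ that contains a nonzero multiple of $z$ and a nonzero multiple of $w$. The existence of an invariant lattice forces $\Gamma$ to be arithmetic. For a rational pair, $\mathcal D(z,w)$ lies in finitely many sets of the form $c\mathbb Z$ (Lemma 3.1), so its gaps do not tend to zero. We show that there is no other obstruction.

**THEOREM 1.1.** *Let $n\ge 6$.*

*(i) If $\Gamma$ is not arithmetic, there is a $\delta=\delta(\Gamma)>0$ such that, for every compact $\Omega\subset\mathbb H^n$,*
$$\Delta(X;z,w)\ll_{\Gamma,\Omega}X^{-\delta}\qquad (X\ge1,\ z,w\in\Omega).$$

*(ii) For any $\Gamma$, $z$, $w$, we have $\Delta(X;z,w)\to0$ as $X\to\infty$ if and only if $(z,w)$ is not rational.*

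A second moment argument reaches two further dimensions. Let
$$\sigma(X,\varepsilon;z,w)=X^{-1}\operatorname{meas}\{t\in[X,2X]:\Delta(t;z,w)>\varepsilon\}.$$

**THEOREM 1.2.** *Let $n\ge4$.*

*(i) If $\Gamma$ is not arithmetic, there is a $\delta=\delta(\Gamma)>0$ such that $\sigma(X,X^{-\delta};z,w)\le X^{-\delta}$ for $z,w$ in any compact set $\Omega$ and $X\ge X_0(\Gamma,\Omega)$.*

*(ii) For any $\Gamma$, $z$, $w$, we have $\sigma(X,\varepsilon;z,w)\to0$ for every $\varepsilon>0$ if and only if $(z,w)$ is not rational.*

**REMARK 1.1.** Lax and Phillips [L-P] count the $\gamma$ with $\cosh d(z,\gamma w)\le X$ with an error $O(X^{n-2+2/(n+1)+\epsilon})$. This gives $\Delta\ll X^{2/(n+1)+\epsilon}$. Phillips and Rudnick [P-R] showed that the error can be $\Omega(X^{n-2})$ for arithmetic groups; see also [K]. To deduce $\Delta\to0$ from a counting theorem one would need the error $o(X^{n-2})$.

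**REMARK 1.2.** In the Euclidean setting, Davenport and Lewis [D-L] asked whether the gaps between the values of an irrational positive definite quadratic form in at least five variables tend to zero. Bentkus and Götze [B-G] proved this for at least nine variables, and Götze [G] for at least five.

**REMARK 1.3.** The theorems give a criterion for arithmeticity in terms of distances. A criterion in terms of traces was conjectured by Sarnak [S1], and proved for non-uniform Fuchsian groups by Geninska and Leuzinger [G-L].

**REMARK 1.4.** The method needs a cusp, and it uses only a sparse part of the orbit. It says nothing about cocompact lattices, and it does not give an asymptotic formula for the number of orbit points in these thin shells.

### 1.2. Outline of the proof

The translations at a cusp form a lattice $\Lambda$ of rank $m=n-1$. Along each coset of this subgroup, $\cosh d(z,\gamma w)$ equals $A|x-\xi|^2+B$ with $x\in\Lambda$. This way of producing shifted quadratic forms is familiar from Sarnak's work on Apollonian packings [S2]. A gap in $\mathcal D(z,w)$ is a gap for all these polynomials at once.

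We first show that a gap forces the shape of $\Lambda$ to be rational, and each shift $\xi$ to be very close to a rational point. The bound for the denominator is linear in $A$.

Applied to finitely many cosets, this shows that $\Gamma$ has rational entries up to scalars, and that $z,w$ are very close to rational points. It remains to exclude unbounded denominators. If they occur, we construct an element of size a small power of $X$ whose shift has denominator larger than $A$ by a power of $X$. This contradicts the linear bound.

### 1.3. Structure of the paper

Section 2 treats a single shifted quadratic form. Section 3 sets up coordinates and proves two algebraic lemmas. In Section 4 we extract rational approximations from a gap, and Section 5 completes the proofs. We write $e(t)=e^{2\pi it}$.

## 2. Gaps between the values of a shifted quadratic form

Fix a lattice $\Lambda\subset\mathbb R^m$, $m\ge3$, with basis $b_1,\dots,b_m$, covolume $v_\Lambda$ and dual $\Lambda^*$. Constants in this section depend only on $\Lambda$. We call $\Lambda$ *integral* if all $b_i\cdot b_j$ are integers. For $\xi\in\mathbb R^m$ let $\mathcal V_\xi=\{|x-\xi|^2:x\in\Lambda\}$.

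Let $Y$ be sufficiently large and $0<\eta,\varepsilon\le1$. We say that $(Y,\eta,\varepsilon)$ is a *gap for* $\xi$ if one of the following holds:

(a) $m\ge5$ and $\operatorname{dist}(Y,\mathcal V_\xi)>\eta$;

(b) the set of $t\in[Y,3Y]$ with $\operatorname{dist}(t,\mathcal V_\xi)>\eta$ has measure at least $\varepsilon Y$.

Put $\nu=1$ in case (a) and $\nu=2$ in case (b). In both cases $\nu m/2\ge5/2$.

### 2.1. Reduction to a theta sum

We follow the method of Davenport and Heilbronn [D-H]. Define
$$\theta(\alpha)=Y^{-m/2}\sum_{x\in\Lambda}e^{-\pi|x-\xi|^2/Y}e(\alpha|x-\xi|^2).$$

**LEMMA 2.1.** *There is an absolute constant $K\ge1$ such that, if $(Y,\eta,\varepsilon)$ is a gap for $\xi$, then*
$$I:=\int_{Y^{-1/2}<|\alpha|\le K/\eta}|\theta(\alpha)|^\nu\,d\alpha\gg\frac{\varepsilon}{Y}.\tag{2.1}$$

*Proof.* Take a nonzero real even Schwartz function $\phi$ with compactly supported Fourier transform, and let $\psi(u)=(1-u^2)\phi(u)^2$. After rescaling $\phi$ we have $\hat\psi(0)>0$. Let $\hat\psi$ be supported in $[-K,K]$. Since $\psi(u)\le0$ for $|u|\ge1$, every $t$ with $\operatorname{dist}(t,\mathcal V_\xi)>\eta$ satisfies
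$$\int_{\mathbb R}\hat\psi(\eta\alpha)\theta(\alpha)e(-\alpha t)\,d\alpha=\frac1{\eta Y^{m/2}}\sum_{x\in\Lambda}e^{-\pi|x-\xi|^2/Y}\psi\Big(\frac{|x-\xi|^2-t}{\eta}\Big)\le0.\tag{2.2}$$
By Poisson summation,
$$\theta(\alpha)=v_\Lambda^{-1}(1-2i\alpha Y)^{-m/2}\sum_{y\in\Lambda^*}e(-y\cdot\xi)\exp\Big(-\frac{\pi Y|y|^2}{1-2i\alpha Y}\Big).$$
The last sum is $O(1)$ for $|\alpha|\le Y^{-1/2}$, and it is $1+o(1)$ for $|\alpha|\le Y^{-3/4}$. Moreover,
$$(1-2i\beta)^{-m/2}=\int_0^\infty f(u)e(\beta u)\,du,\qquad f(u)=\frac{\pi^{m/2}}{\Gamma(m/2)}u^{m/2-1}e^{-\pi u},$$
and the left side is integrable because $m\ge3$. So the range $|\alpha|\le Y^{-1/2}$ contributes
$$\frac{\hat\psi(0)}{v_\Lambda Y}\big(f(t/Y)+o(1)\big)\gg\frac1Y$$
to (2.2), uniformly in $\xi$, $\eta$ and $t\in[Y,3Y]$. The rest of the integral therefore has absolute value $\gg1/Y$.

In case (a) we take $t=Y$ and obtain (2.1). In case (b) this lower bound holds on a set of $t$ of measure at least $\varepsilon Y$, and (2.1) follows from Plancherel's theorem. ∎

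### 2.2. Irrational lattices

The next proof is a version of Götze's argument with successive minima [G]. We include it because we need a power saving, uniformly in $\xi$.

**LEMMA 2.2.** *Suppose that the ratios $b_i\cdot b_j/|b_1|^2$ are algebraic and not all rational. There is a $\delta_0>0$ such that, for large $Y$ and $\eta\varepsilon\ge Y^{-\delta_0}$, the triple $(Y,\eta,\varepsilon)$ is not a gap for any $\xi$.*

*Proof.* Expand $|\theta|^2$, fix the difference $x$ of the two summation variables, and apply Poisson summation to the other one. This gives
$$|\theta(\alpha)|^2\ll Y^{-m/2}\sum_{u\in L_\alpha}e^{-\pi|u|^2/2},$$
where
$$L_\alpha=\big\{\big(Y^{-1/2}x,\ Y^{1/2}(2\alpha x-y)\big):x\in\Lambda,\ y\in\Lambda^*\big\}.$$
The standard symplectic form is integral and unimodular on $L_\alpha$, so $L_\alpha$ is isometric to its dual. By Mahler's transference theorem ([C], Chapter VIII), its successive minima satisfy $\mu_m\mu_{m+1}\asymp1$. Hence $\mu_m\ll1\ll\mu_{m+1}$, and the Gaussian sum is
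$$\ll\prod_{j\le2m}(1+\mu_j^{-1})\ll(\mu_1\cdots\mu_m)^{-1}.$$
Writing $M_j(\alpha)=Y^{1/2}\mu_j$, we obtain
$$|\theta(\alpha)|^2\ll(M_1\cdots M_m)^{-1},\qquad 1\ll M_1\le\dots\le M_m.\tag{2.3}$$

**CLAIM A.** In any interval of length $1$, the set where $M_1(\alpha)\le M$ has measure $O(M^2/Y)$.

*Proof of Claim A.* We may assume that $M/Y^{1/2}$ is smaller than a suitable constant. For each such $\alpha$ there are then $x\in\Lambda\setminus\{0\}$ and $y\in\Lambda^*$ with $|x|\le M$ and $|2\alpha x-y|\le M/Y$. Sort the $\alpha$ by the dyadic range $N\le|x|<2N$, and then into $O(1)$ classes by the direction of $x$, so that $x\cdot x'\ge N^2/2$ within a class. For two members of a class,
$$2(\alpha-\alpha')\,x\cdot x'=y\cdot x'-y'\cdot x+O(MN/Y).$$
If $|\alpha-\alpha'|\le1/(32N^2)$, the integer $y\cdot x'-y'\cdot x$ must vanish, and so $|\alpha-\alpha'|\ll M/(NY)$. Each class thus has measure $O(MN/Y)$. Summing over $1\ll N\le M$ proves the claim.

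**CLAIM B.** There is a $c>0$ such that $M_m(\alpha)>Y^c$ for $Y^{-1/2}\le|\alpha|\le Y^c$ and large $Y$.

*Proof of Claim B.* Put $M=Y^c$ with $c$ small, and suppose the claim fails. Then there are independent pairs $(x_j,y_j)$, $1\le j\le m$, with $|x_j|\le M$ and $|2\alpha x_j-y_j|\le M/Y$.

If the $x_j$ were dependent, they would satisfy an integer relation with coefficients $O(M^m)$. The same combination of the $y_j$ would be $O(M^{m+1}/Y)$, hence zero, which is impossible. So the $x_j$ span a sublattice of index $q\ll M^m$. By Cramer's rule each $qb_i$ is an integer combination of them with coefficients $O(M^{m-1})$. Therefore
$$2\alpha q\,b_i\cdot b_j=k_{ij}+O(M^m/Y),\qquad k_{ij}\in\mathbb Z,\quad k_{ij}\ll M^{m+1}.$$
Since $|\alpha|\ge Y^{-1/2}$, we have $k_{11}\ne0$, and
$$b_i\cdot b_j/|b_1|^2=k_{ij}/k_{11}+O(M^m/Y).$$
For an irrational algebraic ratio and small $c$, this contradicts Liouville's inequality. The claim is proved.

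By (2.3) and Claim B, we have $|\theta|^\nu\ll\min(Y^{-c/2},M_1^{-5/2})$ in the range of (2.1), provided $K/\eta\le Y^c$. Split according to whether $M_1\le Y^{c/5}$, and use Claim A dyadically. We get $I\ll\eta^{-1}Y^{-1-c/10}$, which contradicts (2.1) if $\delta_0=c/20$. ∎

### 2.3. Integral lattices

The linear dependence on $1/\eta$ in the next lemma is essential in Section 5.

**LEMMA 2.3.** *Let $\Lambda$ be integral, let $Y$ be large and $\eta\varepsilon\ge Y^{-1/40}$. If $(Y,\eta,\varepsilon)$ is a gap for $\xi$, then there is an integer $k$ with*
$$1\le k\ll(\eta\varepsilon)^{-1},\qquad\operatorname{dist}(k\xi,\Lambda)\ll Y^{-1/3}.$$

*Proof.* Let $\|\cdot\|$ denote the distance to $\Lambda^*$. Write each $\alpha$ in (2.1) as $a/q+\beta$, with $(a,q)=1$, $q\le Y^{1/2}$ and $|\beta|\le1/(qY^{1/2})$. Then $0<|a|\le2Kq/\eta$. Put $B=|1-2i\beta Y|$, so that $qB\le3Y^{1/2}$. We have
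$$e(\alpha|x-\xi|^2)=e(a|\xi|^2/q)\,e(a|x|^2/q)\,e(-2a\,x\cdot\xi/q)\,e(\beta|x-\xi|^2).$$
Apply Poisson summation in the classes modulo $q\Lambda$. The resulting Gauss sums
$$\sum_{x\in\Lambda/q\Lambda}e\big((a|x|^2+x\cdot y)/q\big),\qquad y\in\Lambda^*,$$
are $O(q^{m/2})$, as one sees by squaring them. Hence
$$|\theta(\alpha)|\ll(qB)^{-m/2}\sum_{y\in\Lambda^*}\exp\Big(-\frac{\pi Y|y+2a\xi|^2}{(qB)^2}\Big)\ll(qB)^{-m/2}\exp\Big(-\frac{\pi Y\|2a\xi\|^2}{2(qB)^2}\Big).$$

If $qB>Y^{1/8}$, then $|\theta|^\nu\ll Y^{-1/32}(qB)^{-9/4}$. Such $\alpha$ contribute to $I$ at most a constant times
$$Y^{-1/32}\sum_q\frac q\eta\,q^{-9/4}\int_{\mathbb R}B^{-9/4}\,d\beta\ll\eta^{-1}Y^{-1-1/32}=o(\varepsilon/Y).$$
If $qB\le Y^{1/8}$ and $\|2a\xi\|>\frac12Y^{-1/3}$, then $\theta(\alpha)\ll\exp(-\pi Y^{1/12}/8)$, which is negligible.

Let $k_0$ be the least positive integer with $\|2k_0\xi\|\le Y^{-1/3}$. The integers $a$ with $\|2a\xi\|\le\frac12Y^{-1/3}$ include $0$, and any two of them differ by at least $k_0$. So at most $4Kq/(\eta k_0)$ of them satisfy $0<|a|\le2Kq/\eta$. Their contribution to $I$ is
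$$\ll\frac1Y\sum_q\frac q{\eta k_0}\,q^{-5/2}\ll\frac1{\eta k_0Y}.$$
By (2.1), $k_0\ll(\eta\varepsilon)^{-1}$. Take $k=2k_0[\Lambda^*:\Lambda]$. ∎

## 3. The group near a cusp

From now on $n\ge4$, $m=n-1$, and constants may depend on $\Gamma$.

### 3.1. Coordinates and standard facts

Let $V=\mathbb R\times\mathbb R^m\times\mathbb R$, with $\langle v,v\rangle=ac-|b|^2$ for $v=(a,b,c)$. The point $z$ with upper half-space coordinates $(\xi(z),y(z))=(\xi,y)$ is the vector $y^{-1}(1,\xi,|\xi|^2+y^2)$. Thus
$$\cosh d(z,w)=\frac{|\xi(z)-\xi(w)|^2+y(z)^2+y(w)^2}{2y(z)y(w)}.\tag{3.1}$$
Translation by $x\in\mathbb R^m$ is the linear map
$$u_x(a,b,c)=(a,\ b+ax,\ c+2b\cdot x+a|x|^2).$$
An isometry $g$ not fixing $\infty$ has the form
$$g=u_p\,s\,u_{-r},\qquad s(a,b,c)=\rho^{-1}(c,Mb,\rho^2a),\tag{3.2}$$
where $p=p_g=g\infty$, $r=r_g=g^{-1}\infty$, and $M=M_g$ is $\rho>0$ times an orthogonal matrix. Consequently
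$$\xi(gz)=p+\frac{M(\xi(z)-r)}{|\xi(z)-r|^2+y(z)^2}.\tag{3.3}$$

We use three standard facts.

1. $\Gamma$ is finitely generated. If $\infty$ is a cusp, then $\Lambda=\{x:u_x\in\Gamma\}$ is a lattice in $\mathbb R^m$, and $y(\gamma w)$ is bounded for $\gamma\in\Gamma$ and $w$ in a compact set. See [G-R].
2. Every subgroup of finite index in $\Gamma$ acts absolutely irreducibly on $V$, by the Borel density theorem [B]. By Burnside's theorem it spans $\operatorname{End}(V)$.
3. Since $n\ge4$, the group $\Gamma$ is conjugate to a group of matrices with algebraic entries. This is a consequence of local rigidity; see [G-R].

Conjugate $\Gamma$ as in fact 3. Its cusps are then algebraic points. After a further conjugation by an algebraic isometry, we may assume that $\infty$ is a cusp and that some $g_0\in\Gamma$ has $r_{g_0}=0$.

We say that the cusp has *rational shape* if all the ratios $b_i\cdot b_j/|b_1|^2$ for $\Lambda$ are rational. In that case we conjugate by an algebraic dilation to make $\Lambda$ integral, and we put
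$$V_{\mathbb Z}=\mathbb Z\times\Lambda\times\mathbb Z,\qquad V_{\mathbb Q}=V_{\mathbb Z}\otimes\mathbb Q.$$

Finally, fix a finite generating set $\mathcal G\ni g_0$ of $\Gamma$, no member of which fixes $\infty$. This is possible because a generator $h$ fixing $\infty$ can be replaced by $g_0h$.

### 3.2. Rational pairs

**LEMMA 3.1.** *If a subgroup of finite index in $\Gamma$ preserves a lattice $L\subset V$, then $\Gamma$ is arithmetic. If $(z,w)$ is rational, then $\mathcal D(z,w)$ lies in a finite union of sets $c_i\mathbb Z$.*

*Proof.* We may assume that the subgroup, say $\Gamma_1$, is normal. Fix $\gamma\in\Gamma$, and consider the bilinear forms $\beta$ on $V$ such that
$$\beta(hv,\gamma^{-1}h\gamma v')=\beta(v,v')\qquad(h\in\Gamma_1).$$
By absolute irreducibility they are the multiples of $\langle v,\gamma v'\rangle$. The equations have rational coefficients in a basis of $L$. Hence $\langle v,\gamma v'\rangle$ is a real multiple of a form that is integral on $L\times L$.

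Taking $\gamma=1$, we see that the lattice $\Gamma_1$ lies in the orthogonal group of an integral form. That group is discrete, so the index is finite and $\Gamma$ is arithmetic. Letting $\gamma$ run over coset representatives of $\Gamma_1$ proves the second statement. ∎

### 3.3. Elements with large denominators

Suppose that $\Lambda$ is integral. Write $P(a,b,c)=(a,b)$. For a nonzero $(a,b)\in\mathbb Q\times\mathbb Q\Lambda$, let $\operatorname{cont}(a,b)$ be the positive rational $t$ for which $(a,b)/t$ is primitive in $\mathbb Z\times\Lambda$.

**LEMMA 3.2.** *Let $\Gamma'\subset GL(V_{\mathbb Q})$ be a subgroup of finite index in $\Gamma$ that preserves no lattice in $V_{\mathbb Q}$. There is a $\kappa>0$ with the following property. For every large $U$ and every primitive $v\in V_{\mathbb Z}$ with $N=\langle v,v\rangle>0$, there is a $g\in\Gamma'$, with norm and common denominator at most $U$, such that*
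$$\operatorname{cont}(Pgv)\ll NU^{-\kappa}.$$

*Proof.* Choose a basis $\mathcal B\subset\Gamma'$ of $\operatorname{End}(V_{\mathbb Q})$. If all traces on $\Gamma'$ were integers, then $\Gamma'$ would lie in the lattice dual to $\mathbb Z\mathcal B$ under the trace form. Then $\sum_{\gamma\in\Gamma'}\gamma V_{\mathbb Z}$ would be an invariant lattice. So some $\gamma_0\in\Gamma'$ has, for some prime $\ell_0$, an eigenvalue of $\ell_0$-adic absolute value $\lambda>1$.

Let $\|\cdot\|_\ell$ be the $\ell$-adic maximum norm in integral bases. Each matrix unit is a fixed rational combination of $\mathcal B$, and $\|v\|_{\ell_0}=1$. So for every $j\ge1$ there is an $h\in\mathcal B$ such that $v'=\gamma_0^jhv$ satisfies
$$\|v'\|_{\ell_0}\gg\|\gamma_0^j\|_{\ell_0}\ge\lambda^j.\tag{3.4}$$

Since $\Gamma'$ is finitely generated, the set $S$ of primes occurring in its denominators is finite. It contains $\ell_0$. Fix $h_0,\dots,h_{|S|}\in\Gamma'$ for which the points $h_i^{-1}\infty$ are distinct. The kernels of the maps $Ph_i$ are then distinct lines. Hence there is a $c>0$, independent of $v'$, such that for each $\ell\in S$ the inequality
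$$\|Ph_iv'\|_\ell\ge c\|v'\|_\ell\tag{3.5}$$
fails for at most one $i$. Choose an $i$ for which (3.5) holds for all $\ell\in S$, and put $g=h_i\gamma_0^jh$.

Any $u\in V_{\mathbb Q}$ with $\langle u,u\rangle=N$ satisfies $|N|_\ell\le\|Pu\|_\ell\|u\|_\ell$. For $\ell\notin S$ we have $\|gv\|_\ell\le1$, and so $\|Pgv\|_\ell\ge|N|_\ell$. For $\ell\in S$ we have $\|v'\|_\ell\ge|N|_\ell^{1/2}\ge|N|_\ell$. Combining these bounds with (3.4) and (3.5), we get
$$\operatorname{cont}(Pgv)^{-1}=\prod_\ell\|Pgv\|_\ell\gg\lambda^j\prod_{\ell\ne\ell_0}|N|_\ell\ge\frac{\lambda^j}N.$$
The norm and the denominator of $g$ are at most $C_0^j$ for a constant $C_0>1$. Take $j=\lfloor\log U/\log C_0\rfloor$. ∎

## 4. First steps of the proofs of the theorems

Fix a compact set $\Omega\subset\mathbb H^n$. Implied constants, and the meaning of "large", may now depend on $\Omega$. The letter $C$ denotes positive exponents that depend only on $n$ and may change from line to line.

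For $z,w\in\Omega$ and $0<\varepsilon\le1$, call $(X,\varepsilon)$ a *gap for* $(z,w)$ if
$$\text{either}\quad n\ge6\ \text{ and }\ \Delta(X;z,w)>\varepsilon,\qquad\text{or}\quad\sigma(X,\varepsilon;z,w)>\varepsilon.$$
This property is symmetric in $z,w$, and it persists when $\varepsilon$ decreases.

### 4.1. Restriction to a parabolic coset

**LEMMA 4.1.** *There is a $\delta_1=\delta_1(\Gamma)>0$ such that the following holds. Let $X$ be large, let $\varepsilon\ge X^{-\delta_1}$, and let $(X,\varepsilon)$ be a gap for $(z,w)$. Then the cusp has rational shape. Moreover, for every $g\in\Gamma$ of norm at most $X^{1/200}$, there is an integer $k$ with*
$$1\le k\ll\frac1{y(gw)\,\varepsilon^2},\qquad\operatorname{dist}\big(k(\xi(gw)-\xi(z)),\Lambda\big)\ll(y(gw)X)^{-1/3}.\tag{4.1}$$

*Proof.* We have $X^{-1/200}\ll y(gw)\ll1$. Put $\xi=\xi(z)-\xi(gw)$ and
$$T(t)=2y(z)y(gw)\,t-y(z)^2-y(gw)^2.$$
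By (3.1),
$$T(\cosh d(z,u_xgw))=|x-\xi|^2\qquad(x\in\Lambda),$$
so $\mathcal V_\xi\subset T(\mathcal D(z,w))$.

Let $Y=T(X)\asymp y(gw)X$. Then $T([X,2X])\subset[Y,3Y]$, and $T$ multiplies lengths by at least $Y/X$. Hence $(Y,\eta,\varepsilon)$ is a gap for $\xi$, where $\eta=c\,y(gw)\varepsilon$ with a small constant $c>0$.

For $g=1$ and $\delta_1$ small, Lemma 2.2 shows that the shape is rational. For general $g$ and $\delta_1\le1/200$, we have $\eta\varepsilon\gg X^{-3/200}$ and $Y\gg X^{199/200}$. So $\eta\varepsilon\ge Y^{-1/40}$, and Lemma 2.3 gives (4.1). ∎

### 4.2. Rational approximations

Coordinates of vectors and matrices are now taken in a basis of $\Lambda$. We call a quantity *nearly rational* if it is within $O(X^{-1/3})$ of one whose coordinates are rational with common denominator $O(\varepsilon^{-C})$.

**LEMMA 4.2.** *Under the assumptions of Lemma 4.1, the quantities $\xi(z)$, $y(z)^2$, $\xi(w)$, $y(w)^2$ are nearly rational. So are $p_g$, $r_g$, $M_g$ for each $g\in\mathcal G$.*

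*Proof.* Fix $g\in\mathcal G$, and put $\omega=\xi(w)-r_g$. By (3.3),
$$F(x):=\xi(gu_xw)-\xi(w)=\frac{\beta(x)}{\alpha(x)},$$
where
$$\alpha(x)=|x+\omega|^2+y(w)^2,\qquad\beta(x)=(p_g-\xi(w))\,\alpha(x)+M_g(x+\omega).\tag{4.2}$$
Let $E=\{\sum k_ib_i:k_i\in\{0,\dots,4\}\}$. Apply Lemma 4.1 to the identity and to the elements $gu_x$, $x\in E$, and subtract. We find that $F(x)$ is nearly rational for every $x\in E$.

Consider the linear system
$$\tilde\alpha(x)F(x)=\tilde\beta(x)\qquad(x\in E).\tag{4.3}$$
Its unknowns are the coefficients of $\tilde\alpha$ and $\tilde\beta$. Here $\tilde\alpha(x)-|x|^2$ is affine in $x$, and each component of $\tilde\beta$ is an affine function plus a multiple of $|x|^2$.

The pair (4.2) is the only solution. Indeed, the difference $(\alpha',\beta')$ of two solutions has $\deg\alpha'\le1$ and satisfies $\alpha'\beta=\alpha\beta'$ on $E$. Both sides have degree at most $4$, so this is a polynomial identity. The quadratic $\alpha$ has no real zero, so it is irreducible over $\mathbb R$. It does not divide any component of $\beta$, since $M_g$ is invertible. Thus $\alpha$ divides $\alpha'$, which gives $\alpha'=0$ and $\beta'=0$.

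So the matrix of (4.3) has full column rank for every $w$. It depends continuously on $w$, and by compactness of $\Omega$ it always has a maximal minor of size $\gg1$. Solve the corresponding square system by Cramer's rule, and replace each $F(x)$ by its rational approximation. The solution changes by $O(X^{-1/3})$ and becomes rational, with denominator $O(\varepsilon^{-C})$.

Hence the coefficients of $\alpha$ and $\beta$ are nearly rational. By (4.2), so are $\omega$, $y(w)^2$, $p_g-\xi(w)$ and $M_g$. For $g=g_0$ we have $\omega=\xi(w)$. Therefore $\xi(w)$ is nearly rational, and then so are all $r_g$ and $p_g$. The statement for $z$ follows by symmetry. ∎

## 5. Conclusion

### 5.1. Gaps force an invariant lattice

**LEMMA 5.1.** *There is a $\delta=\delta(\Gamma)>0$ with the following property. Suppose that for some compact $\Omega$ and arbitrarily large $X$, the pair $(X,X^{-\delta})$ is a gap for some $(z,w)\in\Omega^2$. Then the cusp has rational shape, and a subgroup of finite index in $\Gamma$ preserves a lattice in $V_{\mathbb Q}$.*

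*Proof.* Take $\delta\le\delta_1$ and put $\varepsilon=X^{-\delta}$. The shape is rational by Lemma 4.1.

The coordinates of $p_g,r_g,M_g$, for $g\in\mathcal G$, are fixed algebraic numbers. By Lemma 4.2 they are within $O(X^{-1/3})$ of rationals with denominator $O(X^{C\delta})$. If $\delta$ is small in terms of their degrees, Liouville's inequality shows that they are rational.

In (3.2) we then have $\rho^2=|Mb_1|^2/|b_1|^2\in\mathbb Q$ and $\rho g\in GL(V_{\mathbb Q})$. So every $\gamma\in\Gamma$ becomes rational after multiplication by a scalar whose square is rational. The class of this scalar in $\mathbb R^\times/\mathbb Q^\times$ defines a homomorphism on $\Gamma$. Its image is finitely generated, abelian and killed by $2$, so it is finite. The kernel $\Gamma'\subset GL(V_{\mathbb Q})$ therefore has finite index.

Suppose that $\Gamma'$ preserves no lattice in $V_{\mathbb Q}$. By Lemma 4.2 there is a point $w^*$ with $d(w,w^*)\ll X^{-1/3}$, for which $\xi(w^*)$ and $y(w^*)^2$ are rational with denominator $O(\varepsilon^{-C})$. Let $v\in V_{\mathbb Z}$ be the primitive positive multiple of $w^*$. Then
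$$v=\sqrt N\,w^*,\qquad 1\le N=\langle v,v\rangle\ll\varepsilon^{-C}.$$
Apply Lemma 3.2 with $U=X^{1/200}$. For the resulting $g$, write $gv=(a,b,c)$ and $t=\operatorname{cont}(a,b)$. Then
$$t\ll\varepsilon^{-C}U^{-\kappa}.\tag{5.1}$$

The point $\xi(gw^*)=b/a$ has order exactly $a/t$ in $\mathbb R^m/\Lambda$. The bounds for the norm and the denominator of $g$ give
$$a/t\ll\varepsilon^{-C}U^2.\tag{5.2}$$
Since $g$ is an isometry, $d(gw,gw^*)\ll X^{-1/3}$. It follows that $|\xi(gw)-b/a|\ll X^{-1/3}$, and that
$$a=\frac{\sqrt N}{y(gw^*)}\gg\frac1{y(gw)}.\tag{5.3}$$

Let $k$ be as in (4.1). By Lemma 4.2 there is a positive integer $q\ll\varepsilon^{-C}$ with $\operatorname{dist}(q\xi(z),\Lambda)\ll qX^{-1/3}$. Using $1/y(gw)\ll U$, we obtain
$$\operatorname{dist}(kq\,b/a,\Lambda)\ll\varepsilon^{-C}UX^{-1/3}.$$
By (5.2), this distance is either $0$ or $\gg\varepsilon^CU^{-2}$. For small $\delta$ and large $X$ it must be $0$. Hence $a/t$ divides $kq$, and (4.1) and (5.3) give
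$$\frac at\le kq\ll\frac{\varepsilon^{-C}}{y(gw)}\ll\varepsilon^{-C}a.$$
So $t\gg\varepsilon^C$. Together with (5.1), this gives $X^{\kappa/200}\ll X^{C\delta}$ for arbitrarily large $X$, which is false for small $\delta$. None of the conditions imposed on $\delta$ involves $\Omega$. ∎

### 5.2. Proofs of Theorems 1.1 and 1.2

Let $\Gamma$ be non-arithmetic. By Lemmas 3.1 and 5.1, for large $X$ the pair $(X,X^{-\delta})$ is not a gap for any $(z,w)\in\Omega^2$. This is part (i) of both theorems.

Now let $\Gamma$ be arbitrary and fix $z,w$. Suppose that the convergence in part (ii) of either theorem fails. Then there is a fixed $\varepsilon>0$ such that $(X,\varepsilon)$ is a gap for $(z,w)$ for arbitrarily large $X$. By Lemma 5.1, a subgroup of finite index preserves a lattice $L\subset V_{\mathbb Q}$. By Lemma 4.2, the quantities $\xi(z)$, $y(z)^2$, $\xi(w)$, $y(w)^2$ are limits of rational points with bounded denominators, so they are rational. Hence $y(z)z$ and $y(w)w$ lie in $V_{\mathbb Q}=L\otimes\mathbb Q$, and the pair $(z,w)$ is rational.

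Conversely, let $(z,w)$ be rational. By Lemma 3.1, $\mathcal D(z,w)$ has $O(X)$ elements up to $3X$. So for a sufficiently small fixed $\varepsilon$ we have $\sigma(X,\varepsilon;z,w)\ge1/2$ for all large $X$, and neither convergence holds. This proves both theorems. ∎
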